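\documentclass[a4paper,11pt]{article}

\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lp}[1]{\mathbf{L}^{#1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\tv}{\mathop{\mathrm{TV}}}
\newcommand{\sgn}{\mathop{\mathrm{sgn}}}
\newcommand{\Oo}{\mathcal{O}(1)}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Conservation Laws without Genuine Nonlinearity:\\
  Large Time Profiles and Optimal Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

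\begin{abstract}
  \noindent Consider a strictly hyperbolic $n\times n$ system of
  conservation laws on the line, with no assumption on its
  characteristic fields. We prove that, for large times, every
  integrable solution with small total variation decouples in $\Lp1$
  into $n$ scalar waves. Under a finite order condition, met by all
  analytic fluxes, these waves are explicit: traveling waves and
  generalized $N$--waves. For compactly supported data the rate of
  convergence is $t^{-1/(m(m+1))}$, where $m$ is the highest order of a
  field, and this rate is optimal for every $m\geq2$. The theory of
  DiPerna and Liu is thus extended beyond genuinely nonlinear and
  linearly degenerate fields. Applications are to shear waves in an
  elastic solid and to gases with a nonconvex equation of state.
\end{abstract}

\section{Introduction}
\label{sec:Intro}

Consider a strictly hyperbolic system of $n$ conservation laws
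\begin{equation}
  \label{eq:CP}
  \left\{
    \begin{array}{l}
      \partial_t u+\partial_x f(u)=0\\
      u(0,x)=u_o(x)
    \end{array}
  \right.
\end{equation}
where $u_o$ is an integrable perturbation, with small total variation,
of a constant state that we take to be $0$. By the theorem of Bianchini
and Bressan~\cite{BB}, strict hyperbolicity alone ensures
that~\eqref{eq:CP} has a unique global vanishing viscosity solution.
We determine the behavior of this solution as $t\to+\infty$ in $\Lp1$,
the norm in which waves of decaying amplitude remain visible.

The answer is classical when each characteristic field is genuinely
nonlinear or linearly degenerate. Lax~\cite{Lax} showed that solutions
to a convex scalar law approach an $N$--wave. Convergence to a sum of
$N$--waves, at the rate $t^{-1/6}$, was proved by
DiPerna~\cite{DiPerna} for genuinely nonlinear $2\times2$ systems and
by Liu~\cite{Liu77a} for $n\times n$ systems. For the rate $t^{-1/4}$
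see~\cite{Liu87} and~\cite[Chapter~12]{DafermosBook}. Linearly
degenerate fields, which carry traveling waves, are included
in~\cite{Liu77b,Liu20}.

Basic physical systems fall outside this setting. For instance, plane
waves in an elastic solid obey
\begin{equation}
  \label{eq:elastic}
  \left\{
    \begin{array}{l}
      \partial_t F_k-\partial_x V_k=0\\
      \partial_t V_k-\partial_x\bigl(\partial_{F_k}\mathcal W(F_1,F_2)\bigr)=0
    \end{array}
  \right.
  \qquad k=1,2,
\end{equation}
where $F_1$ is the longitudinal strain, $F_2$ the shear strain,
$V_1,V_2$ are the velocities and $\mathcal W$ is the stored energy. In
an isotropic material $\mathcal W$ is even in $F_2$, and this forces
genuine nonlinearity to fail for shear waves at the state of rest.

Much less is known for such fields. Scalar nonconvex laws are studied
in~\cite{Dafermos85,Kim,LiuPierre}. For systems, Liu~\cite{Liu81}
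proved that the wave pattern approaches that of the Riemann problem
between the states at infinity, which is trivial in our case.
Zumbrun obtained decay rates for nonconvex systems~\cite{Zumbrun2} and
$N$--wave asymptotics for the equations of one dimensional
elasticity~\cite{Zumbrun1}. Classical solutions to weakly linearly
degenerate systems converge to traveling waves~\cite{KongYang}. To our
knowledge, the $\Lp1$ behavior of solutions to a general $n\times n$
system has remained open.

Theorem~\ref{thm:main} settles this question. Let $R_i$ be the $i$-th
rarefaction curve through $0$ and $\lambda_i$ the $i$-th characteristic
speed. For every smooth flux, the large time dynamics of~\eqref{eq:CP}
is that of the $n$ uncoupled equations
\begin{equation}
  \label{eq:scalar}
  \partial_t w_i+\partial_x\varphi_i(w_i)=0,
  \qquad
  \varphi_i(w)=\int_0^w\lambda_i\bigl(R_i(s)\bigr)\dd s .
\end{equation}
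Assume moreover that each $\varphi_i$ is either linear or has a first
nonlinear Taylor term of degree $m_i$, and call $\bar m$ the largest of
these degrees. Then there are explicit solutions $w_i$
to~\eqref{eq:scalar} such that, for compactly supported data,
\begin{equation}
  \label{eq:rate}
  \Bigl\|u(t)-\sum_{i=1}^nR_i\bigl(w_i(t)\bigr)\Bigr\|_{\Lp1}
  \leq C\,t^{-\frac1{\bar m(\bar m+1)}} .
\end{equation}
This exponent cannot be improved, see Proposition~\ref{prop:sharp}. In
the genuinely nonlinear case $\bar m=2$, we thus find that $t^{-1/6}$
is optimal, while $t^{-1/4}$ holds for $N$--waves with two lobes.

The proof uses neither characteristics nor the spreading of rarefaction
waves. We work with the viscous approximations $u^\eps$, in coordinates
that depend on $x/t$ and refine the normalized coordinates
of~\cite{LiZhouKong}. There, \eqref{eq:CP} differs
from~\eqref{eq:scalar} by two errors. The first is due to waves lying
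far from the ray of their own family, and is controlled by the
transversal interaction functional of~\cite{BB}. The second, of size
$\eps|\partial_xu^\eps|^2$, is the viscous form of the cubic error at
shocks through which Colombo and Guerra~\cite{ColomboGuerra} compare
laws having the same smooth solutions. Their bound grows linearly in
time. For genuinely nonlinear or linearly degenerate fields, a time
independent bound on the distance from scalar waves is
in~\cite{ChenXiangZhang}. Here we show that each of the two errors
controls the other, so that their sum is integrable in time and its
tail decays at an explicit rate.

The results are stated in Section~\ref{sec:Main}.
Sections~\ref{sec:Elastic} and~\ref{sec:Gas} apply them to solids and
to gases, and Section~\ref{sec:Proofs} collects the proofs.

\section{Main Result}
\label{sec:Main}

We use the standard terminology of~\cite{DafermosBook}. Our hypotheses
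are the following.
\begin{description}
\item[(H1)] The map $f$ is smooth from a neighborhood of $0\in\R^n$ to
  $\R^n$, and $Df(u)$ has real eigenvalues
  $\lambda_1(u)<\cdots<\lambda_n(u)$, with right eigenvectors
  $r_1(u),\ldots,r_n(u)$.
\end{description}
Set $\bar\lambda_i=\lambda_i(0)$ and let $s\mapsto R_i(s)$ be any smooth
regular parametrization of the integral curve of $r_i$ with $R_i(0)=0$.
Call $P=(P_1,\ldots,P_n)$ the local inverse of
$(s_1,\ldots,s_n)\mapsto\sum_iR_i(s_i)$, so that
$u=\sum_iR_i(P_i(u))$ for $u$ near $0$. Denote by $S^i$ the Kru\v zkov
semigroup of~\eqref{eq:scalar}.
\begin{description}
\item[(H2)] For each $i$, the function
  $s\mapsto\lambda_i(R_i(s))-\bar\lambda_i$ either vanishes identically
  near $0$, in which case we write $i\in\mathcal L$, or has at $0$ a
  zero of finite order $m_i-1\geq1$, in which case we write
  $i\in\mathcal N$.
\end{description}
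This condition involves only $n$ curves, and it holds whenever $f$ is
analytic. Under~\textbf{(H2)}, for $i\in\mathcal N$ we always choose
the parameter along $R_i$ so that
\begin{equation}
  \label{eq:param}
  \varphi_i(s)=\bar\lambda_i\,s+\iota_i\,s^{m_i},
  \qquad\iota_i\in\{-1,1\},
\end{equation}
which amounts to extracting a smooth $(m_i-1)$-th root. We set
$\bar m=\max\bigl(\{2\}\cup\{m_i\colon i\in\mathcal N\}\bigr)$.

For an integer $m\geq2$ and $t>0$, define
\begin{equation}
  \label{eq:G}
  G(t,x)=\max_{k\geq0}\,\bigl(k|x|-t\,k^m\bigr)
  =(m-1)\,t\left(\frac{|x|}{m\,t}\right)^{\frac m{m-1}} .
\end{equation}
The \emph{$N$--waves of order $m$} are the following entropy solutions
to $\partial_tw+\partial_x(w^m)=0$, see~\cite{Lax,LiuPierre}:
\begin{equation}
  \label{eq:N}
  \begin{array}{ll}
    N_{p,q}=\bigl(\one_{\{x<0,\;G<p\}}+\one_{\{x>0,\;G<q\}}\bigr)\,\partial_xG
    &\mbox{with }p,q\geq0,\mbox{ if $m$ is even},\\[4pt]
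    N_M=\sgn(M)\;\one_{\{x>0,\;G<|M|\}}\;\partial_xG
    &\mbox{with }M\in\R,\mbox{ if $m$ is odd}.
  \end{array}
\end{equation}
We say that $N_{p,q}$ has \emph{two lobes} if $p>0$ and $q>0$. An
\emph{$i$--profile} is a function of the form
\begin{displaymath}
  w_i(t,x)=\left\{
    \begin{array}{ll}
      N\bigl(t,\iota_i(x-\bar\lambda_it)\bigr),
      \mbox{ with $N$ an $N$--wave of order $m_i$,}
      &\mbox{if }i\in\mathcal N,\\[2pt]
      W(x-\bar\lambda_it),\mbox{ with }W\in\Lp1(\R;\R),
      &\mbox{if }i\in\mathcal L .
    \end{array}\right.
\end{displaymath}
The $\Lp1$ distance between two $i$--profiles does not depend on time:
it equals $|p-p'|+|q-q'|$, or $|M-M'|$, or $\norm{W-W'}_{\Lp1}$. With
this distance, the $i$--profiles form a complete metric space.

\begin{theorem}
  \label{thm:main}
  Let~\textbf{(H1)} hold. There exists $\delta>0$ such that, for every
  $u_o\in\Lp1(\R;\R^n)$ with $\tv(u_o)\leq\delta$, the vanishing
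  viscosity solution $u$ to~\eqref{eq:CP} has the following properties.
  \begin{enumerate}
  \item The solution decouples into scalar waves:
    \begin{equation}
      \label{eq:decouple}
      \lim_{T\to+\infty}\;\sup_{t\geq T}\;
      \Bigl\|u(t)-\sum_{i=1}^n
      R_i\Bigl(S^i_{t-T}\,P_i\bigl(u(T)\bigr)\Bigr)\Bigr\|_{\Lp1}=0 .
    \end{equation}
  \item If~\textbf{(H2)} also holds, there are unique $i$--profiles
    $w_i$, for $i=1,\ldots,n$, such that
    \begin{equation}
      \label{eq:limit}
      \lim_{t\to+\infty}
      \Bigl\|u(t)-\sum_{i=1}^nR_i\bigl(w_i(t)\bigr)\Bigr\|_{\Lp1}=0 .
    \end{equation}
    The maps $u_o\mapsto w_i$ are Lipschitz continuous in $\Lp1$.
  \item If~\textbf{(H2)} holds and $u_o$ has compact support, there is
    a constant $C$, depending on $u_o$, such that for all large $t$
    \begin{equation}
      \label{eq:rates}
      \norm{P_i\bigl(u(t)\bigr)-w_i(t)}_{\Lp1}\leq
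      \left\{
        \begin{array}{ll}
          C\,t^{-\frac1{m_i(\bar m+1)}}&\mbox{if }i\in\mathcal N,\\[3pt]
          C\,t^{-\frac1{m_i\bar m}}
          &\mbox{if $i\in\mathcal N$ and $w_i$ has two lobes},\\[3pt]
          C\,t^{-\frac1{\bar m}}&\mbox{if }i\in\mathcal L .
        \end{array}\right.
    \end{equation}
    In particular, \eqref{eq:rate} holds.
  \end{enumerate}
\end{theorem}

\noindent See Section~\ref{sec:Proofs} for the proof. No entropy is
assumed to exist, and $\norm{u_o}_{\Lp1}$ may be arbitrarily large.

For $i\in\mathcal N$, the profile $w_i(t)$ has constant integral $M_i$
and tends to $0$ uniformly, so that
$\int_\R R_i(w_i(t))\dd x\to M_i\,R_i'(0)$. Since the integral of $u$
is conserved, \eqref{eq:limit} has the following consequence.

\begin{corollary}
  \label{cor:mass}
  In the setting of~2.~in Theorem~\ref{thm:main}, let
  $\mathcal L=\emptyset$. Then the integrals $M_i$ of the profiles are
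  determined by $\sum_iM_i\,R_i'(0)=\int_\R u_o\dd x$. If all the $m_i$
  are odd, two solutions whose data have the same integral converge to
  each other in $\Lp1$.
\end{corollary}

\begin{remark}
  If some $\lambda_i\circ R_i$ is flat at $0$ without being constant,
  then~\eqref{eq:decouple} still reduces~\eqref{eq:CP} to scalar
  equations, but we claim no explicit profile and no rate. Data with
  different limits at $\pm\infty$ are not considered here.
\end{remark}

\subsection{Optimality of the Rate}

For an integer $m\geq2$, consider the system
\begin{equation}
  \label{eq:example}
  \left\{
    \begin{array}{l}
      \partial_ta+\partial_x(a^m)=0\\
      \partial_tb+\partial_x\left((b-a^2)+(b-a^2)^m
      +\frac{2m}{m+1}\,a^{m+1}\right)=0 .
    \end{array}\right.
\end{equation}
Here $R_1(s)=(s,s^2)$, $R_2(s)=(0,s)$, $\varphi_1(s)=s^m$ and
$\varphi_2(s)=s+s^m$. Hence \textbf{(H1)} and~\textbf{(H2)} hold with
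$m_1=m_2=\bar m=m$.

\begin{proposition}
  \label{prop:sharp}
  For every $m\geq2$, there are compactly supported data
  for~\eqref{eq:example}, with arbitrarily small total variation, such
  that the profiles in Theorem~\ref{thm:main} satisfy
  \begin{displaymath}
    \liminf_{t\to+\infty}\;t^{\frac1{m(m+1)}}\,
    \norm{u(t)-R_1\bigl(w_1(t)\bigr)-R_2\bigl(w_2(t)\bigr)}_{\Lp1}>0 .
  \end{displaymath}
\end{proposition}

\noindent For $m=2$, both fields of~\eqref{eq:example} are genuinely
nonlinear. Thus, already in the classical setting, the rate $t^{-1/4}$
requires a nondegeneracy condition such as that in~\eqref{eq:rates}.

\section{Plane Waves in an Elastic Solid}
\label{sec:Elastic}

In~\eqref{eq:elastic}, denote by subscripts the derivatives of
$\mathcal W$ at the origin, and assume:
\begin{description}
\item[(W)] $\mathcal W$ is smooth, even in $F_2$, and satisfies
  \begin{displaymath}
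    \mathcal W_{11}>\mathcal W_{22}>0,\qquad
    \mathcal W_{111}\neq0,\qquad
    (\mathcal W_{11}-\mathcal W_{22})\,\mathcal W_{2222}
    \neq3\,\mathcal W_{122}^2 .
  \end{displaymath}
\end{description}
The first condition says that pressure waves are faster than shear
waves. The other two are generic.

\begin{lemma}
  \label{lem:elastic}
  Under~\textbf{(W)}, system~\eqref{eq:elastic} satisfies~\textbf{(H1)}
  and~\textbf{(H2)} with $m_1=m_4=2$ and $m_2=m_3=3$. The curves
  $R_1,R_4$ lie in the plane $F_2=V_2=0$, while $R_2'(0),R_3'(0)$ span
  the plane $F_1=V_1=0$.
\end{lemma}

Theorem~\ref{thm:main} and Corollary~\ref{cor:mass} then give the next
result.

\begin{corollary}
  Let~\textbf{(W)} hold. Every solution to~\eqref{eq:elastic} with
  compactly supported datum of sufficiently small total variation
  converges in $\Lp1$ to the superposition of
  \begin{enumerate}
  \item two longitudinal $N$--waves of order $2$, approached at least
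    at the rate $t^{-1/8}$;
  \item two shear $N$--waves of order $3$, approached at least at the
    rate $t^{-1/12}$ and determined by the integrals of $F_2$ and $V_2$.
  \end{enumerate}
  If these two integrals vanish, then
  $\norm{(F_2,V_2)(t)}_{\Lp1}\leq C\,t^{-1/12}$.
\end{corollary}

\section{Gases with a Nonconvex Equation of State}
\label{sec:Gas}

In Lagrangian coordinates, the Euler equations are
\begin{displaymath}
  \partial_t\tau-\partial_xv=0,\qquad
  \partial_tv+\partial_xp=0,\qquad
  \partial_t\bigl(e+\tfrac12v^2\bigr)+\partial_x(p\,v)=0,
\end{displaymath}
where $\tau$ is the specific volume, $v$ the velocity, $e=e(\tau,s)$
the internal energy as a smooth function of volume and entropy, and
$p=-\partial_\tau e$. Assume that $\partial_se>0$ and
$\partial_\tau p<0$ at a background state, and that
$\partial_\tau^mp\neq0$ there for some $m\geq2$. Take the least such
$m$.

The acoustic rarefaction curves are isentropes, along which the speeds
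are $\pm\sqrt{-\partial_\tau p}$, and the middle speed is $0$. Hence,
after translating the background state to the origin, \textbf{(H1)}
and~\textbf{(H2)} hold with $m_1=m_3=m$ and $\mathcal L=\{2\}$. By
Theorem~\ref{thm:main}, a compactly supported perturbation with small
total variation resolves into two $N$--waves of order $m$, at the rate
$t^{-1/(m(m+1))}$, and a stationary entropy wave, at the rate
$t^{-1/m}$. The setting of~\cite{Liu77b,Liu20} is $m=2$, while $m\geq3$
corresponds to a vanishing fundamental derivative.

\section{Proofs}
\label{sec:Proofs}

In the proof of Theorem~\ref{thm:main}, $\Oo$ stands for a quantity
whose bound depends only on $f$ and on the parametrizations $R_i$. In
particular, the bound is independent of $\eps$, $\delta$, $u_o$ and of
time. Constants that may depend on $u_o$ are called $C$. We choose
$r_i$ of constant length, with $r_i(0)=R_i'(0)$.

We first recall what we need from~\cite{BB}.

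\begin{lemma}[Bianchini--Bressan]
  \label{lem:BB}
  Let~\textbf{(H1)} hold. There are $\delta_*,\hat\lambda>0$ with the
  following property. Let $\delta\leq\delta_*$ and $u_o\in\Lp1$ with
  $\tv(u_o)\leq\delta$. Let $u^\eps$ solve
  $\partial_tu^\eps+\partial_xf(u^\eps)=\eps\,\partial^2_{xx}u^\eps$
  with datum $u_o$.
  \begin{enumerate}
  \item $\tv(u^\eps(t))=\Oo\,\delta$, and $u^\eps(t)\to u(t)$ in
    $\Lp1_{\rm loc}$ as $\eps\to0$. Both $u^\eps(t)$ and $u(t)$ are
    $\Lp1$--Lipschitz functions of $u_o$, with constant $\Oo$.
  \item If $u_o$ vanishes outside $[-\bar t,\bar t\,]$, with
    $\bar t\geq1$, then $u^\eps(t)\to u(t)$ in $\Lp1(\R;\R^n)$, and
    $u(t,x)=0$ for $t\geq\bar t$ and $|x|>\hat\lambda t$.
  \item For $\eps$ small and $t\geq1$ we have
    $\eps|\partial_xu^\eps|=\Oo$, and there are scalar functions
    $v_i=\Oo\,|\partial_xu^\eps|$ such that
    \begin{gather}
      \label{eq:decomp}
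      \partial_xu^\eps=\sum_iv_i\,r_i(u^\eps)+\Oo\,\eps\,|\partial_xu^\eps|^2,\\
      \label{eq:v}
      \partial_tv_i+\partial_x(\tilde\lambda_iv_i)-\eps\,\partial^2_{xx}v_i=\psi_i,
      \qquad
      |\tilde\lambda_i-\bar\lambda_i|
      +\int_1^{+\infty}\!\!\int_\R|\psi_i|\dd x\dd t=\Oo\,\delta .
    \end{gather}
  \end{enumerate}
\end{lemma}

\noindent Item~1.~is~\cite[Theorem~1]{BB}, and item~2.~adds the
exponential tail bounds of~\cite[Sections~12--13]{BB}. Item~3.~is the
rescaled form of statements proved in~\cite{BB} for $\eps=1$:
Corollary~2.2; the decomposition $\partial_xu=\sum_iv_i\tilde r_i$ of
formulas~(3.3)--(3.4), constructed in Sections~4--6 with
$\tilde r_i=r_i(u)+\Oo\,v_i$; and the bounds on the source terms in
Sections~7--10.

The next lemma is the transversal interaction estimate
of~\cite[Section~7]{BB}, written for subsolutions.

\begin{lemma}
  \label{lem:transversal}
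  Let $g_1,g_2\geq0$ be bounded, integrable in $x$ and satisfy
  $\partial_tg_i+\partial_x(\Lambda_ig_i)-\eps\,\partial^2_{xx}g_i\leq h_i$
  on $[a,b]\times\R$, with $h_i\geq0$, $\Lambda_i$ bounded and
  $\inf\Lambda_2-\sup\Lambda_1\geq c>0$. Set
  $\mathcal M_i(t)=\norm{g_i(a)}_{\Lp1}+\int_a^t\norm{h_i(\tau)}_{\Lp1}\dd\tau$.
  Then $\norm{g_i(t)}_{\Lp1}\leq\mathcal M_i(t)$ and
  \begin{displaymath}
    \int_a^b\!\!\int_\R g_1\,g_2\dd x\dd t
    \leq\frac1c\,\mathcal M_1(b)\,\mathcal M_2(b) .
  \end{displaymath}
\end{lemma}

\begin{proof}
  The first bound follows by integration. Let
  $\mathcal K(s)=c^{-1}\min\{1,e^{cs/(2\eps)}\}$, so that
  $\mathcal K'\geq0$ and $c\,\mathcal K'-2\eps\,\mathcal K''$ is the
  Dirac mass at $0$. Then
  $Q(t)=\iint\mathcal K(x-y)\,g_1(t,x)\,g_2(t,y)\dd x\dd y$ satisfies
  $Q'\leq-\int g_1g_2\dd x+c^{-1}(\mathcal M_1\mathcal M_2)'$. Since
  $Q\geq0$ and $Q(a)\leq c^{-1}\mathcal M_1(a)\mathcal M_2(a)$, the
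  second bound follows.
\end{proof}

The last ingredient concerns approximate solutions to a scalar
equation. We prove it after Theorem~\ref{thm:main}.

\begin{lemma}
  \label{lem:scalar}
  Let $m\geq2$ be an integer, $0<\alpha\leq1/m$ and $K\geq m$. Call
  $\Sigma$ the Kru\v zkov semigroup of $\partial_tw+\partial_x(w^m)=0$.
  Assume that, for all $t\geq T\geq1$, the function $z(t)$ vanishes
  outside $[-Kt,Kt]$ and
  \begin{equation}
    \label{eq:quasi}
    \norm{z(t)}_{\Lp\infty}\leq1,\qquad
    \norm{z(t)}_{\Lp1}\leq K,\qquad
    \norm{z(t)-\Sigma_{t-T}\,z(T)}_{\Lp1}\leq K\,T^{-\alpha}.
  \end{equation}
  Then there are an $N$--wave $N$ of order $m$ and a constant $C$ such
  that, for large $t$,
  \begin{displaymath}
    \norm{z(t)-N(t)}_{\Lp1}\leq C\,t^{-\gamma/m},
    \qquad\mbox{where }\gamma=\frac\alpha{1+\alpha} .
  \end{displaymath}
  If $N$ has two lobes, then $\gamma$ can be replaced by $\alpha$.
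\end{lemma}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
  In Steps~1--5 we use only~\textbf{(H1)} and assume that $u_o$
  vanishes outside $[-\bar t,\bar t\,]$, with $\bar t\geq1$. We work on
  $t\geq\bar t$. Note that $|u^\eps|=\Oo\,\delta$ and
  $\norm{u^\eps(t)}_{\Lp1}\leq C$.

  \paragraph{Step~1:} Coordinates adapted to one family.

  Fix $j$ and define, for $z$ near $0\in\R^n$,
  \begin{displaymath}
    \Psi^j(z)=R_j(z_j)+\sum_{l\neq j}
    \Bigl[\exp(z_l\,r_l)\bigl(R_j(z_j)\bigr)-R_j(z_j)\Bigr],
  \end{displaymath}
  where $\exp(s\,r_l)$ is the flow of $r_l$. The matrix $D\Psi^j(0)$
  has columns $r_1(0),\ldots,r_n(0)$, whatever $j$. Thus $\Psi^j$ is a
  local diffeomorphism, and the functions
  $z^j=(\Psi^j)^{-1}(u^\eps)$ satisfy
  \begin{equation}
    \label{eq:charts}
    z^j-z^{j'}=\Oo\,|u^\eps|^2\qquad\mbox{for all }j,j' .
  \end{equation}
  In the rest of this step we write $z$ for $z^j$, and set
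  \begin{displaymath}
    y_l=\sum_{k\notin\{j,l\}}|z_k|,\qquad
    E_j=\sum_{l=1}^ny_l\,|v_l|+\eps\,|\partial_xu^\eps|^2 .
  \end{displaymath}
  By construction, where $y_l=0$ the vector $\partial_{z_l}\Psi^j(z)$
  is parallel to $r_l(\Psi^j(z))$, with eigenvalue
  \begin{displaymath}
    b_l(z_j,z_l)=\lambda_l\bigl(\exp(z_lr_l)(R_j(z_j))\bigr)
    \quad\mbox{if }l\neq j,
    \qquad b_j(z_j)=\varphi_j'(z_j)\quad\mbox{if }l=j .
  \end{displaymath}
  This has two consequences. First, all the components of
  $(D\Psi^j)^{-1}r_l$ other than the $l$-th are $\Oo\,y_l$.
  By~\eqref{eq:decomp}, $|\partial_xz_l|=\Oo\,(|v_l|+E_j)$, so that
  \begin{equation}
    \label{eq:yl}
    \sum_{l=1}^ny_l\,|\partial_xz_l|=\Oo\,E_j .
  \end{equation}
  Second, the $l$-th column of $(D\Psi^j)^{-1}\,Df\,D\Psi^j$ is $b_l$
  times the $l$-th unit vector, up to an error $\Oo\,y_l$. The change
  of variables in the viscous term produces an error
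  $\Oo\,\eps|\partial_xu^\eps|^2$. Hence, by~\eqref{eq:yl},
  \begin{equation}
    \label{eq:z}
    \partial_tz_k+b_k\,\partial_xz_k-\eps\,\partial^2_{xx}z_k=\Oo\,E_j,
    \qquad k=1,\ldots,n .
  \end{equation}
  Set $\Phi^j_j=\varphi_j(z_j)$ and
  $\Phi^j_k=\int_0^{z_k}b_k(z_j,s)\dd s$ for $k\neq j$. For $k\neq j$,
  the difference between $\partial_x\Phi^j_k$ and $b_k\,\partial_xz_k$
  is $\Oo\,|z_k|\,|\partial_xz_j|$, and $|z_k|\leq y_j$.
  Using~\eqref{eq:yl} again,
  \begin{equation}
    \label{eq:zcons}
    \partial_tz_k+\partial_x\Phi^j_k-\eps\,\partial^2_{xx}z_k=\Oo\,E_j,
    \qquad\Phi^j_k=\bigl(\bar\lambda_k+\Oo\,|u^\eps|\bigr)z_k .
  \end{equation}
  Multiplying~\eqref{eq:z} by $2z_k$, summing over $k$ and arguing in
  the same way, we get
  \begin{equation}
    \label{eq:zenergy}
    \partial_t|z|^2+\partial_xQ^j-\eps\,\partial^2_{xx}|z|^2
    +2\eps\,|\partial_xz|^2=\Oo\,\delta\,E_j,
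    \qquad Q^j=\sum_k\bar\lambda_kz_k^2+\Oo\,|u^\eps|^3 .
  \end{equation}

  \paragraph{Step~2:} Gluing the coordinates.

  Fix $d>0$ with $\bar\lambda_{i+1}-\bar\lambda_i\geq4d$ for all $i$,
  and introduce the disjoint sectors
  $\Gamma_j=\{(t,x)\colon|x-\bar\lambda_jt|\leq d\,t\}$. Let
  $\chi_j=\chi_j(x/t)$, for $j=1,\ldots,n$, be a smooth partition of
  unity with $\chi_j=1$ on $\Gamma_j$ and $\chi_j'$ compactly
  supported. Define
  \begin{gather*}
    \rho_k=\sum_j\chi_j\,|z^j_k|,\qquad
    \hat\rho_k=\rho_k\,(1-\one_{\Gamma_k}),\\
    e=\sum_k\hat\rho_k\Bigl(\frac\delta t+\sum_{l\neq k}|v_l|\Bigr)
    +\eps\bigl(|\partial_xu^\eps|^2+|\partial_xu^\eps|+|u^\eps|\bigr) .
  \end{gather*}
  For $k\neq j$ we have $\chi_j|z^j_k|\leq\hat\rho_k$, since $\chi_j$
  vanishes on $\Gamma_k$. Moreover, the points where some $\chi_j'$ is
  not zero lie outside all the sectors. Therefore
  \begin{equation}
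    \label{eq:Ee}
    \chi_jE_j\leq e,\qquad\qquad
    |u^\eps|=\Oo\sum_k\hat\rho_k\quad\mbox{where }\chi_j'\neq0 .
  \end{equation}
  Multiply~\eqref{eq:zcons} by $\chi_j\sgn z_k^j$, apply Kato's
  inequality and sum over $j$. The terms containing derivatives of the
  $\chi_j$ are
  \begin{displaymath}
    \sum_j\Bigl(|z_k^j|\,\partial_t\chi_j+\sgn(z_k^j)\,\Phi_k^j\,\partial_x\chi_j\Bigr)
    -\eps\sum_j\Bigl(2\,\partial_x\chi_j\,\partial_x|z_k^j|
    +|z_k^j|\,\partial^2_{xx}\chi_j\Bigr).
  \end{displaymath}
  By~\eqref{eq:charts} and since $\sum_j\chi_j=1$, the first sum is
  $\Oo\,|u^\eps|^2/t$, and it vanishes where all the $\chi_j'$ do. So
  it is $\Oo\,e$ by~\eqref{eq:Ee}. The remaining term is
  $\Oo\,\eps(|u^\eps|+|\partial_xu^\eps|)$. We obtain
  \begin{equation}
    \label{eq:rho}
    \partial_t\rho_k+\partial_x(\Lambda_k\rho_k)-\eps\,\partial^2_{xx}\rho_k
    \leq\Oo\,e,
    \qquad|\Lambda_k-\bar\lambda_k|=\Oo\,\delta .
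  \end{equation}
  The same computation applies to~\eqref{eq:zenergy}, and every error
  term has one more factor $\Oo\,\delta$. Setting
  $H(t)=\int_\R\sum_j\chi_j|z^j|^2\dd x$, it gives for $T'\geq T$
  \begin{equation}
    \label{eq:dissip}
    \int_T^{T'}\!\!\!\int_\R\eps\,|\partial_xu^\eps|^2\dd x\dd t
    \leq\Oo\,|H(T)-H(T')|+\Oo\,\delta\int_T^{T'}\!\!\!\int_\R e\dd x\dd t .
  \end{equation}
  We take $\delta$ so small that $\Lambda_k$, $\tilde\lambda_k$ and
  $\varphi_k'$ differ from $\bar\lambda_k$ by at most $d/2$ on the
  range of values involved.

  By Lemma~\ref{lem:BB}, $\int_\R e\dd x\leq C$ uniformly in $t$ and
  $\eps$. Along a sequence $\eps\to0$, these functions of $t$ converge
  weakly$^*$ in $\Lp\infty$. Thus the limit
  \begin{displaymath}
    \mu(T,T')=\lim_{\eps\to0}\int_T^{T'}\!\!\!\int_\R e\dd x\dd t
  \end{displaymath}
  exists for all $\bar t\leq T\leq T'<+\infty$, and it is the integral
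  over $[T,T']$ of a nonnegative function. The quantities $z^j$,
  $\hat\rho_k$, $H$ converge to the corresponding quantities computed
  on $u$. In formulas not involving $\eps$ we use the same symbols for
  these limits, and we set
  $s(t)=\sum_k\norm{\hat\rho_k(t)}_{\Lp1}$.

  \paragraph{Step~3:} There is $\Theta\geq1$, depending only on $f$,
  such that for $T'\geq T\geq\Theta\,\bar t$ and $l\neq k$
  \begin{gather}
    \label{eq:stray}
    s(T)\leq\Oo\,\mu(T/\Theta,T),\qquad
    \int_T^{T'}\frac{s(t)}t\dd t\leq\Oo\,\mu(T/\Theta,T'),\\
    \label{eq:cross}
    \limsup_{\eps\to0}\int_T^{T'}\!\!\!\int_\R\hat\rho_k\,|v_l|\dd x\dd t
    \leq\Oo\,\delta\,\mu(T/\Theta,T') .
  \end{gather}

  Let $\kappa$ be smooth and nondecreasing, equal to $0$ on
  $\left]-\infty,0\right]$ and to $1$ on $\left[1,+\infty\right[$. For
  $t\geq a\geq\bar t$, set
  \begin{displaymath}
    g_\pm(t,x)=\rho_k(t,x)\;
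    \kappa\Bigl(\pm\bigl(x-\bar\lambda_k(t-a)\bigr)
    -\hat\lambda\,a-\tfrac d2\,(t-a)\Bigr).
  \end{displaymath}
  Since $|\Lambda_k-\bar\lambda_k|\leq d/2$, the operator
  $\partial_t+\Lambda_k\partial_x$ applied to either cutoff gives a
  nonpositive function. The viscous terms due to the cutoffs are
  $\Oo\,\eps(|u^\eps|+|\partial_xu^\eps|)$. Hence $g_+$ and $g_-$ also
  satisfy~\eqref{eq:rho}. By~2.~in Lemma~\ref{lem:BB},
  $\norm{g_\pm(a)}_{\Lp1}\to0$ as $\eps\to0$. Finally, with
  $\Theta=1+2\,(1+\hat\lambda+\max_i|\bar\lambda_i|)/d$, we have
  $\hat\rho_k\leq g_++g_-$ for $t\geq\Theta a$.

  Choose $a=T/\Theta$. Integration of the inequality for $g_\pm$ gives
  the first bound in~\eqref{eq:stray}. The second follows from the
  first by Fubini's theorem, with an extra factor $\ln\Theta$.
  Lemma~\ref{lem:transversal}, applied to $g_\pm$ and $|v_l|$ by means
  of~\eqref{eq:v}, gives~\eqref{eq:cross}.

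  \paragraph{Step~4:} The total error is finite.

  Insert~\eqref{eq:dissip}, \eqref{eq:stray} and~\eqref{eq:cross} in
  the definition of $\mu$. The terms
  $\eps(|\partial_xu^\eps|+|u^\eps|)$ disappear in the limit, so that
  \begin{equation}
    \label{eq:key}
    \mu(T,T')\leq\Oo\,|H(T)-H(T')|+\Oo\,\delta\,\mu(T/\Theta,T')
    \qquad\mbox{for }T'\geq T\geq\Theta\,\bar t .
  \end{equation}
  Now $H$ is bounded and
  $\mu(T/\Theta,T')=\mu(T/\Theta,T)+\mu(T,T')$. For $\delta$ small, it
  follows that $\mu(T,T')$ is bounded independently of $T'$. Hence
  $\mu(T):=\mu(T,+\infty)$ is finite, and $\mu(T)\to0$ as
  $T\to+\infty$.

  \paragraph{Step~5:} Set $\zeta_j=z^j_j\,\one_{\Gamma_j}$, computed on
  $u$. Then, for $t\geq T\geq\Theta\,\bar t$,
  \begin{gather}
    \label{eq:Pzeta}
    \norm{P_j(u(t))-\zeta_j(t)}_{\Lp1}\leq\Oo\,\mu(t/\Theta),\qquad
    \Bigl|H(t)-\sum_j\norm{\zeta_j(t)}_{\Lp2}^2\Bigr|
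    \leq\Oo\,\delta\,\mu(t/\Theta),\\
    \label{eq:compare}
    \bigl\|\zeta_j(t)-S^j_{t-T}\,\zeta_j(T)\bigr\|_{\Lp1}
    \leq\Oo\,\mu(T/\Theta) .
  \end{gather}

  In $\Gamma_i$ we have $|z^i_k|=\hat\rho_k$ for $k\neq i$, and so
  $u=R_i(\zeta_i)+\Oo\sum_k\hat\rho_k$. Outside all the sectors,
  $u=\Oo\sum_k\hat\rho_k$. Moreover, $P_j(R_i(s))$ equals $s$ if $i=j$
  and $0$ otherwise. Thus~\eqref{eq:Pzeta} follows
  from~\eqref{eq:stray}.

  Let $w^\eps$ solve
  $\partial_tw^\eps+\partial_x\varphi_j(w^\eps)=\eps\,\partial^2_{xx}w^\eps$
  with $w^\eps(T)=\zeta_j(T)$. Subtract this equation
  from~\eqref{eq:zcons} with $k=j$, multiply by
  $\chi_j\sgn(z^j_j-w^\eps)$ and integrate. With
  $D=|z_j^j-w^\eps|$, using~\eqref{eq:Ee} we get
  \begin{displaymath}
    \int_\R(\chi_jD)(t)\dd x\leq\int_\R(\chi_jD)(T)\dd x
    +\Oo\int_T^t\!\!\int_\R
    \Bigl(e+\frac D\tau\,\one_{\{\chi_j'\neq0\}}\Bigr)\dd x\dd\tau .
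  \end{displaymath}
  As $\eps\to0$, $w^\eps(\tau)$ converges in $\Lp1$ to
  $S^j_{\tau-T}\zeta_j(T)$, which vanishes outside $\Gamma_j$. In the
  limit, the left hand side is at least that of~\eqref{eq:compare}. The
  right hand side is at most
  $s(T)+\Oo\,\mu(T)+\Oo\int_T^ts(\tau)\,\tau^{-1}\dd\tau$. We conclude
  by~\eqref{eq:stray}.

  \paragraph{Step~6:} Proof of~1.

  The semigroups $S^j$ are contractions in $\Lp1$. So, for compactly
  supported data, \eqref{eq:decouple} follows from Steps~4 and~5. A
  general $u_o$ is the $\Lp1$ limit of the data $u_o\one_{[-\nu,\nu]}$,
  whose total variation does not exceed that of $u_o$. By~1.~in
  Lemma~\ref{lem:BB}, the norm in~\eqref{eq:decouple} is a Lipschitz
  function of $u_o$, uniformly in $t$ and $T$. This
  proves~\eqref{eq:decouple} in general.

  \paragraph{Step~7:} Existence of profiles
  satisfying~\eqref{eq:rates} for compactly supported data.

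  Let~\textbf{(H2)} hold and $T'\geq T\geq2\Theta\bar t$. If
  $j\in\mathcal L$ and $\delta$ is small, $S^j$ acts as a translation.
  Since $|\zeta_j|=\Oo\,\delta$, \eqref{eq:compare} gives
  \begin{displaymath}
    \left|\norm{\zeta_j(T)}^2_{\Lp2}-\norm{\zeta_j(T')}^2_{\Lp2}\right|
    \leq\Oo\,\delta\,\mu(T/\Theta) .
  \end{displaymath}
  If $j\in\mathcal N$, we use~\eqref{eq:param} and the estimate
  of~\cite{BenilanCrandall} for homogeneous semigroups. In the notation
  of Lemma~\ref{lem:scalar}, it reads
  $\tv\bigl((\Sigma_tw)^m\bigr)\leq2\norm w_{\Lp1}/((m-1)t)$, and hence
  $\|S^j_tw\|_{\Lp\infty}\leq(2\norm w_{\Lp1}/t)^{1/m_j}$.
  Applying~\eqref{eq:compare} from the time $T/2$, we find
  \begin{displaymath}
    \norm{\zeta_j(t)}^2_{\Lp2}\leq C\,T^{-1/m_j}
    +\Oo\,\delta\,\mu\bigl(T/(2\Theta)\bigr)\qquad\mbox{for all }t\geq T .
  \end{displaymath}
  Insert these bounds and~\eqref{eq:Pzeta} in~\eqref{eq:key}, and let
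  $T'\to+\infty$:
  \begin{displaymath}
    \mu(T)\leq C\,T^{-1/\bar m}+\Oo\,\delta\,\mu\bigl(T/(2\Theta)\bigr) .
  \end{displaymath}
  For $\delta$ small, the function $Y(T)=T^{1/\bar m}\mu(T)$ then
  satisfies $Y(T)\leq C+\frac12Y(T/(2\Theta))$. It is bounded on
  $[\bar t,2\Theta\bar t\,]$, hence for all $T\geq\bar t$. We have
  proved that
  \begin{equation}
    \label{eq:mudecay}
    \mu(T)\leq C\,T^{-1/\bar m} .
  \end{equation}
  For $j\in\mathcal L$, by~\eqref{eq:compare} and~\eqref{eq:mudecay}
  the functions $\zeta_j(t,\cdot+\bar\lambda_jt)$ converge in $\Lp1$ at
  the rate $t^{-1/\bar m}$. For $j\in\mathcal N$, let
  $z(t,x)=\zeta_j(t,\bar\lambda_jt+\iota_jx)$ for $t\geq\Theta\bar t$,
  and $z(t)=z(\Theta\bar t\,)$ for $1\leq t\leq\Theta\bar t$. Then
  Lemma~\ref{lem:scalar} applies with $m=m_j$, $\alpha=1/\bar m$ and
  $K$ large. Together with~\eqref{eq:Pzeta}, this
  gives~\eqref{eq:rates}.

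  \paragraph{Step~8:} Proof of~2.~and~3.

  Condition~\eqref{eq:limit} is equivalent to
  $\norm{P_i(u(t))-w_i(t)}_{\Lp1}\to0$ for all $i$. If it holds for
  $u,w_i$ and for $u',w_i'$, then the distance between $w_i$ and $w_i'$
  is
  \begin{displaymath}
    \lim_{t\to+\infty}\norm{P_i(u(t))-P_i(u'(t))}_{\Lp1}
    \leq\Oo\,\norm{u_o-u_o'}_{\Lp1} .
  \end{displaymath}
  This proves uniqueness and Lipschitz continuity, and Step~7 then
  gives~3. For a general $u_o$, the profiles of the data
  $u_o\one_{[-\nu,\nu]}$ form Cauchy sequences. Their limits
  satisfy~\eqref{eq:limit}, again by~1.~in Lemma~\ref{lem:BB}.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:scalar}]
  Here $C$ denotes constants that may depend on $z$. We compare
  primitives of solutions, as in~\cite{Kim,Lax}. By~\eqref{eq:quasi},
  $M_T=\int_\R z(T)\dd x$ has a limit $M$, and
  $|M_T-M|\leq KT^{-\alpha}$.

  \paragraph{Step~1:} The case $m$ even.

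  Let $U_T(y)=\int_{-\infty}^yz(T)\dd x$, $p_T=-\min U_T$ and
  $q_T=M_T+p_T$. The primitive of $\Sigma_\tau z(T)$ is given by the
  Lax formula $\min_y\,[U_T(y)+G(\tau,x-y)]$. In particular, $\Sigma$
  preserves the minimum of the primitive. By~\eqref{eq:quasi}, there
  are $p,q\geq0$ with $|p_T-p|+|q_T-q|\leq CT^{-\alpha}$.

  Fix a large $t$. Let $\ell=t^{1/m}$, $1\leq T\leq\ell$, $\tau=t-T$,
  $L=KT$ and
  \begin{displaymath}
    \bar U(x)=\min_{|y|\leq L}\bigl[U_T(y)+G(\tau,x-y)\bigr] .
  \end{displaymath}
  The primitive of $\Sigma_\tau z(T)$ equals $\bar U$ on $[-L,L]$,
  $\min\{\bar U,M_T\}$ for $x\geq L$, and $\min\{\bar U,0\}$ for
  $x\leq-L$. On each of these two half lines $\bar U$ is strictly
  monotone and tends to $+\infty$. Also, $\bar U(L)\leq M_T$ and
  $\bar U(-L)\leq0$. Hence there are $x_-\leq-L$ and $x_+\geq L$ with
  \begin{equation}
    \label{eq:xpm}
    \Sigma_\tau z(T)=\one_{]x_-,x_+[}\;\partial_x\bar U,
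    \qquad\bar U(x_-)=0,\qquad\bar U(x_+)=M_T .
  \end{equation}
  Since $G(\tau,|x_\pm|-L)\leq K$, we have $|x_\pm|\leq B\ell$, with
  $B$ depending only on $K$ and $m$. Note that
  $|\partial_xG(\tau,x)|\leq C/\ell$ for $|x|\leq(B+K)\ell$.

  Let $L'\leq L$ be such that $[-L',L']$ contains a minimum point of
  $U_T$ and, for $|x|\leq B\ell$, all the minimizers defining
  $\bar U(x)$. The choice $L'=L$ is always possible. For a.e.\
  $|x|\leq B\ell$,
  \begin{displaymath}
    \partial_xG(\tau,x-L')\leq\partial_x\bar U(x)\leq\partial_xG(\tau,x+L'),
    \qquad|\bar U(x)+p_T-G(\tau,x)|\leq C\,L'/\ell .
  \end{displaymath}
  As $\partial_xG$ is increasing, the first bound shows that the
  $\Lp1$ distance between $\partial_x\bar U$ and $\partial_xG(\tau)$ on
  $[-B\ell,B\ell]$ is at most $CL'/\ell$. The second,
  with~\eqref{eq:xpm}, gives
  $|G(\tau,x_-)-p_T|+|G(\tau,x_+)-q_T|\leq CL'/\ell$. Therefore
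  $\norm{\Sigma_\tau z(T)-N_{p_T,q_T}(\tau)}_{\Lp1}\leq CL'/\ell$. By
  self--similarity,
  $\norm{N_{p,q}(\tau)-N_{p,q}(t)}_{\Lp1}\leq CT/t\leq C/\ell$. Thus
  \begin{equation}
    \label{eq:even}
    \norm{z(t)-N_{p,q}(t)}_{\Lp1}\leq C\Bigl(T^{-\alpha}+\frac{1+L'}\ell\Bigr) .
  \end{equation}
  The choice $T=\ell^{1/(1+\alpha)}$, $L'=L$ gives the bound
  $C\ell^{-\gamma}$.

  Assume now that $c=\frac14\min\{p,q\}>0$, and fix $T_*\geq1$ with
  $KT_*^{-\alpha}\leq c$. For large $T$, by the bound on $x_\pm$, the
  function $\Sigma_{T-T_*}z(T_*)$ vanishes outside $[-L',L']$, where
  $L'=BT^{1/m}\leq L$. By~\eqref{eq:quasi} and since $p_T,q_T\geq3c$,
  we have $U_T\geq-p_T+2c$ outside $[-L',L']$. Take $T=\vartheta\ell$,
  with $\vartheta$ a constant so small that the oscillation of
  $y\mapsto G(\tau,x-y)$ on $[-L,L]$ is at most $c$ for
  $|x|\leq B\ell$. Then this $L'$ is admissible. Since
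  $\alpha\leq1-1/m$, \eqref{eq:even} gives the bound $C\ell^{-\alpha}$.

  \paragraph{Step~2:} The case $m$ odd: reduction to a bound on the
  support.

  Comparison with the rarefactions from $0$ to $\pm1$ centered at
  $x=-KT$ gives
  \begin{equation}
    \label{eq:fan}
    |\Sigma_{t-T}\,z(T)|(x)\leq\partial_xG\bigl(t-T,(x+KT)_+\bigr) .
  \end{equation}
  In Step~3 we find constants $C_1\geq2$ and $C_2$ such that, for
  $0<k\leq1$, $T=k^{\gamma-1}$ and $t\geq C_1k^{\gamma-m}$,
  \begin{equation}
    \label{eq:support}
    \bigl(\Sigma_{t-T}\,z(T)\bigr)(x)=0\qquad\mbox{for a.e. }
    x>X:=t\,k^{m-1}+\frac{|M|}k+C_2\,T .
  \end{equation}
  Note that $T^{-\alpha}=kT=k^\gamma$. Call $h$ the right hand side
  of~\eqref{eq:fan} multiplied by $\one_{\{x\leq X\}}$, so that
  $|\Sigma_{t-T}z(T)|\leq h$ and $\int_\R h\dd x=G(t-T,X+KT)$.

  If $M=0$, define $k$ by $t=C_1k^{\gamma-m}$. Then $X\leq CT$,
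  and~\eqref{eq:G} gives $\int_\R h\dd x\leq Ck^\gamma$. Hence
  $\norm{z(t)}_{\Lp1}\leq Ck^\gamma\leq Ct^{-\gamma/m}$.

  If $M\neq0$, we may assume $M>0$, since $\Sigma$ commutes with
  $z\mapsto-z$. Define $k$ by $M=(m-1)\,t\,k^m$, which is allowed for
  large $t$. Then $X-C_2T=m\,t\,k^{m-1}$ is the right endpoint of the
  support of $N_M(t)$. Thus $N_M(t)\leq h$ and, by~\eqref{eq:G},
  $\int_\R h\dd x\leq M+C\,(kT+T/t)\leq M+Ck^\gamma$. Both $N_M(t)$ and
  $\Sigma_{t-T}z(T)$ lie below $h$ and have integral at least
  $M-Kk^\gamma$. So both are within $Ck^\gamma$ of $h$ in $\Lp1$, and
  $\norm{z(t)-N_M(t)}_{\Lp1}\leq Ck^\gamma\leq Ct^{-\gamma/m}$.

  \paragraph{Step~3:} Proof of~\eqref{eq:support}.

  Let $\tilde z(t)=z(t)$ for $t\leq T$ and
  $\tilde z(t)=\Sigma_{t-T}z(T)$ for $t\geq T$. Then $\tilde z$
  satisfies the assumptions of the lemma with the same $K$. Set
  $W(t,x)=-\int_x^{+\infty}\tilde z(t,y)\dd y$. It suffices to prove
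  that $W(t,x)\geq0$ for $x>X$, since the same argument applied to $-z$
  gives $W(t,x)\leq0$.

  The primitive of an entropy solution, normalized in this way, is a
  viscosity solution to $\partial_tW+(\partial_xW)^m=0$. An infimum of
  functions $bx-tb^m-c_b$, with $b\in[0,1]$ and $c_b$ bounded, is a
  Lipschitz viscosity subsolution. Indeed, its superdifferentials lie
  in the convex hull of the points $(-b^m,b)$, and $b^m$ is convex on
  $[0,1]$. By the comparison principle, lower bounds of this form are
  propagated by $\Sigma$.

  Let $\omega=2/(3m-1)$. Since $m\geq3$, we have
  $m\omega\,(\frac12-2^{-m})\geq\frac38m\omega>\frac14\geq\gamma$. Fix
  $\sigma>1$ such that
  \begin{equation}
    \label{eq:sigma}
    m\,\omega\left(\tfrac12-2^{-m}s^{m-1}\right)\geq\gamma\,s^{\gamma-1}
    \qquad\mbox{for all }s\in[1,\sigma] .
  \end{equation}
  Let $k_j=\sigma^{J-j}k$ for $j=0,\ldots,J$, where $J$ is such that
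  $1/\sigma<k_0\leq1$. For a large constant $A$, independent of $k$,
  define
  \begin{gather*}
    T_j=k_j^{\gamma-1},\qquad
    t_j=2^{-m}\omega A\,k_j^{\gamma-m},\qquad
    x_j=\tfrac12\,m\,\omega A\,T_j,\\
    \Pi_b(t,x)=b\,x-t\,b^m-A\,b^\gamma,\qquad
    B_j=\min\Bigl\{\Pi_{k_j}-|M|,\;\min_{0\leq b\leq k_j}\Pi_b\Bigr\} .
  \end{gather*}
  Then $1\leq T_j\leq T$ and, for large $A$, $t_j\geq2T_j$. Let
  $e_j=Kt_j^{-\alpha}$ if $t_j<T$ and $e_j=0$ otherwise, so that
  $\|\tilde z(t_{j+1})-\Sigma_{t_{j+1}-t_j}\tilde z(t_j)\|_{\Lp1}\leq e_j$.
  Set $\eta_j=k^\gamma+\sum_{i=j}^Je_i$. The $t_j$ grow geometrically,
  so there is $C_0$, independent of $A$ and $k$, with
  \begin{equation}
    \label{eq:eta}
    \eta_j\leq C_0\,k_j^\gamma\quad\mbox{for all }j,\qquad\qquad
    \eta_j\leq C_0\,t_{j+1}^{-\alpha}\quad\mbox{if }e_j>0 .
  \end{equation}
  We prove by induction that
  \begin{equation}
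    \label{eq:induction}
    W(t_j,x)\geq\min\bigl\{0,\;B_j(t_j,x)+\eta_j\bigr\}
    \qquad\mbox{for all }x\in\R .
  \end{equation}

  \smallskip\noindent\emph{The case $j=0$.} For $x\geq Kt_0$ we have
  $W(t_0,x)=0$. For $x\leq Kt_0$ we have $W(t_0,x)\geq-K$ and
  $\Pi_b(t_0,x)\leq A\,(K\sigma^mb-b^\gamma)$. Fix $b\leq1/\sigma$ such
  that the last bracket is negative. Then
  $B_0(t_0,x)+\eta_0\leq-K$ for large $A$.

  \smallskip\noindent\emph{Advancing the time.}
  Assume~\eqref{eq:induction} for some $j<J$. By comparison,
  $W\geq\min\{0,B_j+\eta_j\}-e_j$ at time $t_{j+1}$. We claim that
  \begin{equation}
    \label{eq:half}
    W(t_{j+1},x)\geq\min\bigl\{0,\;B_j(t_{j+1},x)+\eta_{j+1}\bigr\} .
  \end{equation}
  This is clear if $e_j=0$, and also if $x\geq Kt_{j+1}$, where $W=0$.
  Otherwise take $b=t_{j+1}^{-1-\alpha}$, which is at most $k_j$
  because $t_{j+1}\geq T_j$. By~\eqref{eq:eta}, for large $A$,
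  \begin{displaymath}
    B_j(t_{j+1},x)\leq\Pi_b(t_{j+1},x)\leq(K-A)\,t_{j+1}^{-\alpha}\leq-\eta_j .
  \end{displaymath}
  Hence $W\geq B_j+\eta_j-e_j=B_j+\eta_{j+1}$ at this point,
  proving~\eqref{eq:half}.

  \smallskip\noindent\emph{Lowering the slope.} Write $i=j+1$. For
  $x\geq x_i$ and $b=s\,k_i$ with $s\in[1,\sigma]$, \eqref{eq:sigma}
  gives
  \begin{displaymath}
    \partial_b\Pi_b(t_i,x)\geq A\,k_i^{\gamma-1}
    \Bigl[m\,\omega\bigl(\tfrac12-2^{-m}s^{m-1}\bigr)-\gamma\,s^{\gamma-1}\Bigr]\geq0 .
  \end{displaymath}
  Thus $B_j(t_i,x)\geq B_i(t_i,x)$, and for these $x$ the
  bound~\eqref{eq:induction} with index $i$ follows
  from~\eqref{eq:half}.

  For $x\leq x_i$, compare $\tilde z(t_i)$ with
  $\Sigma_{t_i-T_i}z(T_i)$ and use~\eqref{eq:fan}:
  \begin{displaymath}
    W(t_i,x)\geq-G(t_i-T_i,\,x_i+KT_i)-|M|-2K\,k_i^\gamma .
  \end{displaymath}
  Now $G(t_i,x_i)=(m-1)\,\omega A\,k_i^\gamma$, while $T_i/t_i$ and
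  $T_i/x_i$ are at most a constant times $1/A$. Hence
  $W(t_i,x)\geq-G(t_i,x_i)-|M|-C_0'\,k_i^\gamma$, with $C_0'$
  independent of $A$ and $k$. On the other hand,
  \begin{displaymath}
    \Pi_{k_i}(t_i,x_i)+G(t_i,x_i)
    =A\,k_i^\gamma\Bigl[\omega\bigl(\tfrac{3m}2-1-2^{-m}\bigr)-1\Bigr]
    \leq-\tfrac12\,\omega A\,k_i^\gamma .
  \end{displaymath}
  Since $\Pi_{k_i}$ is increasing in $x$, for
  $\frac12\omega A\geq C_0+C_0'$ we conclude that
  \begin{displaymath}
    W(t_i,x)\geq\Pi_{k_i}(t_i,x)-|M|+\eta_i\geq B_i(t_i,x)+\eta_i .
  \end{displaymath}
  The induction is complete.

  \smallskip Finally, $\eta_J=k^\gamma$ and $\tilde z$ is an exact
  solution for $t\geq t_J$. So $W\geq\min\{0,B_J+k^\gamma\}$ for all
  $t\geq t_J$. Choose $C_1=2^{-m}\omega A$ and $C_2=A^{1/\gamma}$. For
  $x>X$ and $b=s\,k$ with $s\in[0,1]$,
  \begin{displaymath}
    \Pi_b(t,x)+k^\gamma\geq s\,|M|
    +k^\gamma\bigl((As^\gamma)^{1/\gamma}-As^\gamma+1\bigr)\geq s\,|M| .
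  \end{displaymath}
  Therefore $B_J+k^\gamma\geq0$, and $W\geq0$, for $x>X$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:sharp}]
  We construct a solution starting at time $t=1$. This is harmless,
  since a bounded shift in $t$ and $x$ changes an $N$--wave of order
  $m$ by at most $Ct^{-1/m}$ in $\Lp1$.

  For a small $\theta>0$, let $a_-(t)=\theta\,t^{-1/m}$ and
  $\xi(t)=m\,t\,a_-(t)^{m-1}$. Set $(a,b)=0$ for $x<0$, and
  \begin{displaymath}
    a=\bigl(x/(m\,t)\bigr)^{1/(m-1)},\qquad b=a^2
    \qquad\mbox{for }0<x<\xi(t) .
  \end{displaymath}
  This is a centered $1$--rarefaction. At $x=\xi(t)$ it is joined to
  the state $(0,\beta(t))$. Since $\xi'=a_-^{m-1}$, the
  Rankine--Hugoniot conditions reduce to
  \begin{equation}
    \label{eq:beta}
    (1-a_-^{m-1})\,\beta+\beta^m=\frac{m-1}{m+1}\;a_-^{m+1} .
  \end{equation}
  They define a smooth, positive and decreasing function $\beta$,
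  comparable with $\theta^{m+1}t^{-1-1/m}$.

  For $x>\xi(t)$, set $a=0$ and let $b=\beta(\tau)$ on the lines
  \begin{equation}
    \label{eq:lines}
    x=\xi(\tau)+\bigl(1+m\,\beta(\tau)^{m-1}\bigr)(t-\tau),
    \qquad1\leq\tau\leq t .
  \end{equation}
  The right hand side is strictly decreasing in $\tau$. So this defines
  a smooth solution to $\partial_tb+\partial_x(b+b^m)=0$, increasing in
  $x$. We cut it off at the curve $X'=1+b(t,X)^{m-1}$, $X(1)=\xi(1)$,
  which remains between $\xi$ and the line $\tau=1$, and set $b=0$ for
  $x>X(t)$.

  The result is a weak solution to~\eqref{eq:example}, with total
  variation at most $C\theta$ at all times. Both shocks satisfy the Liu
  condition, because $s^m$ is convex for $s\geq0$.
  By~\cite{BressanDeLellis}, a weak solution that takes values in the
  domain of the semigroup and has Liu admissible shocks is the
  vanishing viscosity solution.

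  Here $P_2(u)=b-a^2$ equals $b$ on $\left]\xi(t),X(t)\right[$ and
  vanishes elsewhere. It is nonnegative, and the time derivative of its
  integral is given by~\eqref{eq:beta}. Hence the integral increases to
  a positive limit, and $w_2$ consists of a single positive lobe. In
  particular, \eqref{eq:limit} implies that $X(t)\geq t+c\,t^{1/m}$ for
  some $c>0$ and all large $t$.

  Choose $c'>0$ so small that $x_h=t+m\,t\,h^{m-1}$ is less than $X(t)$
  for all $h\in[c't^{-1/m},2c't^{-1/m}]$. For large $t$, each such $h$
  equals $\beta(\tau)$ for a $\tau$ comparable with $t^{1/(m+1)}$. At
  time $t$, the corresponding line~\eqref{eq:lines} lies to the left of
  $x_h-\tau/2$. Thus $w_2\leq h<P_2(u)$ on
  $\left]x_h-\tau/2,x_h\right[$. Integrating in $h$, for some $c''>0$,
  \begin{displaymath}
    \norm{P_2(u(t))-w_2(t)}_{\Lp1}\geq c''\,t^{-\frac1m}\,t^{\frac1{m+1}}
    =c''\,t^{-\frac1{m(m+1)}} .
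  \end{displaymath}
  Since $P_2$ is Lipschitz continuous, the statement follows.
\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem:elastic}]
  The squares of the characteristic speeds are the eigenvalues of
  $D^2\mathcal W$. Along a rarefaction curve, $(F_1,F_2)$ follows the
  corresponding eigenvector of $D^2\mathcal W$, and
  $\mathrm dV_k=-\lambda\,\mathrm dF_k$. On $F_2=0$ the Hessian is
  diagonal. This gives~\textbf{(H1)}, the statements on the $R_i$ and,
  since $\mathcal W_{111}\neq0$, also $m_1=m_4=2$.

  On the shear curves, $F_1$ is an even function of $F_2$. The first
  row of the eigenvector equation gives
  \begin{displaymath}
    F_1=-\frac{\mathcal W_{122}}{2\,(\mathcal W_{11}-\mathcal W_{22})}\;F_2^2
    +\Oo\,F_2^4 .
  \end{displaymath}
  By the second row, the eigenvalue is
  \begin{displaymath}
    \partial^2_{F_2F_2}\mathcal W+\partial^2_{F_1F_2}\mathcal W\;
    \frac{\mathrm dF_1}{\mathrm dF_2}
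    =\mathcal W_{22}+\frac12\left(\mathcal W_{2222}
      -\frac{3\,\mathcal W_{122}^2}{\mathcal W_{11}-\mathcal W_{22}}\right)F_2^2
    +\Oo\,F_2^4 ,
  \end{displaymath}
  so that $m_2=m_3=3$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BenilanCrandall} P.~B\'enilan and M.~G. Crandall.
  Regularizing effects of homogeneous evolution equations. In
  \emph{Contributions to Analysis and Geometry}, pages 23--39. Johns
  Hopkins Univ. Press, 1981.

\bibitem{BB} S.~Bianchini and A.~Bressan. Vanishing viscosity solutions
  of nonlinear hyperbolic systems. \emph{Ann. of Math.}, 161:223--342,
  2005.

\bibitem{BressanDeLellis} A.~Bressan and C.~De~Lellis. A remark on the
  uniqueness of solutions to hyperbolic conservation laws.
  \emph{Arch. Ration. Mech. Anal.}, 247, 2023. arXiv:2305.17203.

\bibitem{ChenXiangZhang} G.-Q. Chen, W.~Xiang and Y.~Zhang. Weakly
  nonlinear geometric optics for hyperbolic systems of conservation
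  laws. \emph{Comm. Partial Differential Equations}, 38:1936--1970,
  2013.

\bibitem{ColomboGuerra} R.~M. Colombo and G.~Guerra. Conservation laws
  with coinciding smooth solutions but different conserved variables.
  \emph{Z. Angew. Math. Phys.}, 69, 2018.

\bibitem{Dafermos85} C.~M. Dafermos. Regularity and large time
  behaviour of solutions of a conservation law without convexity.
  \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 99:201--239, 1985.

\bibitem{DafermosBook} C.~M. Dafermos. \emph{Hyperbolic Conservation
    Laws in Continuum Physics}. Springer, fourth edition, 2016.

\bibitem{DiPerna} R.~J. DiPerna. Decay and asymptotic behavior of
  solutions to nonlinear hyperbolic systems of conservation laws.
  \emph{Indiana Univ. Math. J.}, 24:1047--1071, 1975.

\bibitem{Kim} Y.-J. Kim. Potential comparison and asymptotics in scalar
  conservation laws without convexity. \emph{J. Differential
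    Equations}, 244:40--51, 2008.

\bibitem{KongYang} D.-X. Kong and T.~Yang. Asymptotic behavior of
  global classical solutions of quasilinear hyperbolic systems.
  \emph{Comm. Partial Differential Equations}, 28:1203--1220, 2003.

\bibitem{Lax} P.~D. Lax. Hyperbolic systems of conservation laws II.
  \emph{Comm. Pure Appl. Math.}, 10:537--566, 1957.

\bibitem{LiZhouKong} T.-T. Li, Y.~Zhou and D.-X. Kong. Weak linear
  degeneracy and global classical solutions for general quasilinear
  hyperbolic systems. \emph{Comm. Partial Differential Equations},
  19:1263--1317, 1994.

\bibitem{Liu77a} T.-P. Liu. Decay to $N$-waves of solutions of general
  systems of nonlinear hyperbolic conservation laws. \emph{Comm. Pure
    Appl. Math.}, 30:585--610, 1977.

\bibitem{Liu77b} T.-P. Liu. Linear and nonlinear large-time behavior of
  solutions of general systems of hyperbolic conservation laws.
  \emph{Comm. Pure Appl. Math.}, 30:767--796, 1977.

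\bibitem{Liu81} T.-P. Liu. Admissible solutions of hyperbolic
  conservation laws. \emph{Mem. Amer. Math. Soc.}, 30(240), 1981.

\bibitem{Liu87} T.-P. Liu. Pointwise convergence to $N$-waves for
  solutions of hyperbolic conservation laws. \emph{Bull. Inst. Math.
    Acad. Sinica}, 15:1--17, 1987.

\bibitem{Liu20} T.-P. Liu. $N$-waves for conservation laws with linear
  degeneracy. \emph{Bull. Inst. Math. Acad. Sin. (N.S.)}, 15:187--216,
  2020.

\bibitem{LiuPierre} T.-P. Liu and M.~Pierre. Source-solutions and
  asymptotic behavior in conservation laws. \emph{J. Differential
    Equations}, 51:419--441, 1984.

\bibitem{Zumbrun1} K.~Zumbrun. $N$-waves in elasticity. \emph{Comm.
    Pure Appl. Math.}, 46:75--95, 1993.

\bibitem{Zumbrun2} K.~Zumbrun. Decay rates for nonconvex systems of
  conservation laws. \emph{Comm. Pure Appl. Math.}, 46:353--386, 1993.

\end{thebibliography}

\end{document}
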